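\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator*{\slim}{s-lim}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ass}{Assumption}
\renewcommand{\theass}{\Alph{ass}}

\title{Optimal decay conditions in long-range scattering theory for Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how fast the first or second derivatives of a potential on $\R^n$, $n\geq2$, must decay to guarantee the existence of modified wave operators. If $|\nabla V(x)|\leq F(|x|)$ with $F$ nonincreasing and $rF(r)$ square integrable, then the Dollard wave operators exist and are complete. If $rF(r)$ is not square integrable, we construct a potential obeying this bound for which no choice of phase gives a modified wave operator, although the spectrum is purely absolutely continuous. For a bound $G$ on the second derivatives, the known sufficient condition $rG(r)\in L^1$ is shown to be necessary. When it fails, there is a potential which scatters every state into one fixed countable set of directions. The proofs are time-dependent.
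\end{abstract}

\section{Introduction}

This paper is concerned with the minimal hypotheses under which a Schr\"odinger operator with a decaying potential has modified wave operators. Sufficient conditions have been refined over many years, and they take the form of radial bounds on the first or the second derivatives of the potential. We find the necessary and sufficient condition in both cases. For the first derivatives it is an $L^2$ condition, which is strictly weaker than the $L^1$ condition used so far. For the second derivatives it is the known $L^1$ condition.

Let $\cH=L^2(\R^n)$, $p=-i\nabla$, and
\[
H=H_0+V,\qquad H_0=\tfrac12p^2 .
\]

\begin{ass}
$V=V_S+V_L$, where $V_S$ and $V_L$ are real-valued, $V_S$ is measurable, $V_L$ is Lipschitz continuous, and $V_L(x)\to0$ as $|x|\to\infty$. There are bounded, nonincreasing and integrable functions $F_S$, $F$ on $[0,\infty)$ such that
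\[
|V_S(x)|\leq F_S(|x|),\qquad |\nabla V_L(x)|\leq F(|x|)\quad\text{a.e.}
\]
\end{ass}

The condition on $V_L$ says that the force is integrable along an escaping trajectory, so that the velocity should have a limit. This is indeed the case. By \cite[Theorem~4.4.1]{DG}, under Assumption~A there are vectors $P^\pm$ of commuting self-adjoint operators on the continuous subspace $\cH_c(H)$ such that
\begin{equation}\label{av}
a(P^\pm)\psi=\lim_{t\to\pm\infty}e^{itH}a(x/t)e^{-itH}\psi
=\lim_{t\to\pm\infty}e^{itH}a(p)e^{-itH}\psi
\end{equation}
for $\psi\in\cH_c(H)$ and continuous $a$ vanishing at infinity. Moreover, the joint spectral measure of $P^\pm$ vanishes on $\{0\}$. We call $P^\pm$ the \emph{asymptotic velocities}.

A \emph{modified wave operator} is a limit of the form
\[
\slim_{t\to\pm\infty}e^{itH}e^{-iS(t,p)}
\]
with a real-valued function $S$. It is \emph{complete} if its range is the absolutely continuous subspace $\cH_{ac}(H)$. The Dollard wave operators $W_\pm$ correspond to
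\[
S_D(t,\xi)=\tfrac12t\xi^2+\int_0^tV_L(s\xi)\,ds .
\]

\begin{thm}\label{T1}
Let $n\geq1$. Suppose Assumption~A holds with
\begin{equation}\label{L2}
\int_1^\infty r^2F(r)^2\,dr<\infty .
\end{equation}
Then $W_\pm$ exist, and $\Ran W_\pm=\cH_{ac}(H)=\cH_c(H)$.
\end{thm}

Theorem~\ref{T1} is proved in Section~3, after a study of time-dependent potentials in Section~2. The next theorem shows that \eqref{L2} cannot be weakened at all.

\begin{thm}\label{T2}
Let $n\geq2$, and let $F$ be a positive nonincreasing function for which \eqref{L2} fails. Then there is a smooth potential $V\geq0$ with the following properties.\newline
(1) $|\nabla V(x)|\leq F(|x|)$, and $\partial^\alpha V(x)=o(|x|^{-1-|\alpha|/2})$ as $|x|\to\infty$ for every $\alpha$.\newline
(2) The spectrum of $H$ is purely absolutely continuous.\newline
(3) The spectral measures of $P^\pm$ are singular with respect to the Lebesgue measure on $\R^n$.
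\end{thm}

The proof is given in Section~4. We now turn to the second derivatives. If $V\to0$ at infinity and $|\nabla^2V(x)|\leq G(|x|)$, where $G$ is bounded and nonincreasing with
\begin{equation}\label{L1}
\int_1^\infty rG(r)\,dr<\infty ,
\end{equation}
then complete modified wave operators are known to exist \cite[Section~4.7]{DG}. One might expect an $L^2$ improvement here as well, but there is none.

\begin{thm}\label{T3}
Let $n\geq2$, and let $G$ be a positive nonincreasing function for which \eqref{L1} fails. Then there are a smooth potential $V\geq0$ satisfying Assumption~A, and a countable set $Z\subset S^{n-1}$, with the following properties.\newline
(1) $|\nabla^2V(x)|\leq G(|x|)$.\newline
(2) The spectrum of $H$ is purely absolutely continuous.\newline
(3) The spectral measures of $\pm P^\pm$ are concentrated on the rays $\{r\omega\mid r>0\}$, $\omega\in Z$.
\end{thm}

This is proved in Section~5. A singular asymptotic velocity is incompatible with every modified free evolution (Lemma~\ref{crit}), and so we obtain the following criteria.

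\begin{cor}\label{C}
For the potentials of Theorems~\ref{T2} and \ref{T3}, $e^{itH}e^{-iS(t,p)}$ converges weakly to zero as $t\to\pm\infty$ for every real-valued measurable $S$. Consequently, if $n\geq2$ and $F$, $G$ are positive, bounded and nonincreasing, then:\newline
(1) Modified wave operators exist for all $V$ vanishing at infinity with $|\nabla V|\leq F(|x|)$ if and only if \eqref{L2} holds.\newline
(2) They exist for all $V$ vanishing at infinity with $|\nabla^2V|\leq G(|x|)$ if and only if \eqref{L1} holds.\newline
Both statements remain true if completeness is required in addition to existence.
\end{cor}

For example, if $F(r)=r^{-3/2}(\log r)^{-a}$ for large $r$, the criterion is $a>1/2$. In particular, the standard long-range bounds $\partial^\alpha V=O(|x|^{-\varepsilon-|\alpha|})$, imposed only for $|\alpha|\leq1$, guarantee the existence of modified wave operators exactly when $\varepsilon>1/2$.

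\medskip
Modified wave operators were introduced by Dollard \cite{Do} for the Coulomb potential. Their existence for general long-range potentials was studied by Buslaev--Matveev \cite{BM}, Alsholm--Kato \cite{AK} and H\"ormander \cite{Ho1}. Completeness was then proved by many authors, by stationary and by time-dependent methods (see \cite{En}, \cite[Chapter~30]{Ho2}, \cite{Si}, and the accounts in \cite{DG,Ya2}). The weakest radial hypotheses known to us are those in the book of Derezi\'nski and G\'erard \cite[Chapters~3 and 4]{DG}. They are \eqref{L1} and, for the Dollard wave operators,
\begin{equation}\label{old}
\int_1^\infty r^{1/2}F(r)\,dr<\infty .
\end{equation}
More recently, Ito and Skibsted \cite{IS} have developed the stationary theory for $C^2$ long-range potentials. In the example above, \eqref{old} requires $a>1$. The gain in Theorem~\ref{T1} is thus logarithmic, but it cannot be obtained by splitting the potential into parts covered by the earlier theorems. We explain this in Appendix~A.

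In the negative direction, Yafaev found potentials with additional scattering channels, in which the particle is confined near a ray (\cite{Ya1,Ya2}; see also \cite[Section~3.8]{DG}). In these examples wave operators exist but are not complete. We know of no earlier example in which the potential satisfies Assumption~A and the asymptotic velocity has no absolutely continuous part. For potentials homogeneous of degree zero, which do not decay, the concentration of states along critical directions was studied by Herbst \cite{He} and Herbst--Skibsted \cite{HS}. The proof of Theorem~\ref{T3} uses the same attraction to local minima, on infinitely many angular scales.

Several other ideas are borrowed. The reduction to a time-dependent potential follows Sigal \cite{Si} and \cite{DG}. In place of Cook's method we estimate the inner product of two evolutions which agree at a large time. This device was used for nonlinear equations by Tsutsumi and Yajima \cite{TY}, and a related comparison appears in Xie's recent work on the Hartree equation \cite{Xi}. Theorem~\ref{T2} is modeled on the theorem that a Riesz product is singular when its coefficients are not square summable \cite[Chapter~V]{Zy}, and the bounded complex products in its proof are a classical tool for lacunary series.

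We do not treat the sum of a potential satisfying \eqref{L2} and one satisfying \eqref{L1}, nor the stationary theory under \eqref{L2}. Both seem worth studying.

\medskip
Our notation is as follows. The norm and the inner product of $L^2$ are $\norm{\cdot}$ and $(\cdot,\cdot)$, and $H^k$ are the Sobolev spaces. $\cS$ is the Schwartz class, and $\cF$ is the unitary Fourier transform. We write $\hat x=x/|x|$, and $1_E$ for the indicator function of $E$. A \emph{dyadic} number is one of the form $2^m$, $m=1,2,\dots$. We only consider $t\to+\infty$, since complex conjugation reverses the time.

\section{Time-dependent potentials}

Let $Q(t,y)$ be a real-valued function on $[1,\infty)\times\R^n$. In this section we suppose that $t\mapsto Q(t)\in L^\infty$ is continuous, and that
\[
\norm{\nabla Q(t)}_\infty\leq tf(t)
\]
with a locally bounded, integrable function $f$. We consider the equation
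\begin{equation}\label{td}
i\partial_t\varphi=\bigl(H_0+Q(t,x/t)\bigr)\varphi ,
\end{equation}
in which the force is bounded by $f(t)$. We define $z(t)$ and $v(t)$ by
\[
z(t)=\cF e^{itH_0}\varphi(t),\qquad
\varphi(t,x)=(it)^{-n/2}e^{ix^2/2t}\,v(t,x/t).
\]
Then $|z(t)|^2$ and $|v(t)|^2$ are the distributions of $p$ and of $x/t$ in the state $\varphi(t)$. The formula for the kernel of $e^{-itH_0}$ gives $v(t)=e^{-i\Delta/2t}z(t)$. The unitary operator $\cF e^{itH_0}$ transforms
\begin{equation}\label{dict}
a(p),\quad a(x/t),\quad x-tp\qquad\text{into}\qquad
a,\quad e^{i\Delta/2t}ae^{-i\Delta/2t},\quad i\nabla ,
\end{equation}
respectively. Hence \eqref{td} is equivalent to each of the equations
\begin{gather}
i\partial_tz=K(t)z,\qquad K(t)=e^{i\Delta/2t}Q(t)e^{-i\Delta/2t},\label{zeq}\\
i\partial_tv=-\frac1{2t^2}\Delta v+Q(t)v.\label{veq}
\end{gather}
The operators $K(t)$ are bounded, self-adjoint and strongly continuous in $t$. Thus the Dyson series defines a unitary propagator $Y(t,s)$ for \eqref{zeq}. We compare it with the multiplication operator
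\[
Y_0(t,s)=\exp\Bigl(-i\int_s^tQ(\tau)\,d\tau\Bigr).
\]

\begin{lem}\label{form}
Let $a$ be bounded and Lipschitz continuous, and let $z_1,z_2\in H^1$. Then
\[
\bigl|(z_1,(e^{i\Delta/2t}ae^{-i\Delta/2t}-a)z_2)\bigr|
\leq\frac{\norm{\nabla a}_\infty}{2t}
\bigl(\norm{\nabla z_1}\norm{z_2}+\norm{z_1}\norm{\nabla z_2}\bigr).
\]
\end{lem}

\begin{proof}
The functions $u_k(\sigma)=e^{-i\sigma\Delta/2}z_k$ are continuous in $H^1$ and continuously differentiable in $H^{-1}$. We have
\[
\frac d{d\sigma}\int a\,\overline{u_1}u_2\,dy
=\frac i2\int\nabla a\cdot(\overline{u_1}\nabla u_2-u_2\nabla\overline{u_1})\,dy .
\]
The norms $\norm{u_k}$ and $\norm{\nabla u_k}$ do not depend on $\sigma$. Integration over $0\leq\sigma\leq1/t$ gives the claim.
\end{proof}

\begin{lem}\label{meas}
(1) $Y(t,s)$ leaves $H^1$ invariant, and for $t\geq T\geq1$,
\begin{equation}\label{grow}
\norm{\nabla Y(t,T)u}\leq\norm{\nabla u}+\norm u\int_T^tsf(s)\,ds .
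\end{equation}
The same holds for $Y_0$.\newline
(2) Let $z\in H^1$, $\norm z=1$, and $z(t)=Y(t,1)z$. Then $\norm{\nabla z(t)}=o(t)$, and both $|z(t)|^2dy$ and $|v(t)|^2dy$ converge weakly to a probability measure $\mu_z$. If $\rho$ is either of these two densities, and $a$ is bounded and Lipschitz continuous, then
\begin{equation}\label{rate}
\Bigl|\int a\,d\mu_z-\int a\rho\,dy\Bigr|
\leq\norm{\nabla a}_\infty\Bigl(\frac2t\norm{\nabla z(t)}+\int_t^\infty f(s)\,ds\Bigr).
\end{equation}
\end{lem}

\begin{proof}
(1) $K(t)$ is bounded on $H^1$, locally uniformly in $t$, so the Dyson series converges in $H^1$. If $u(t)=Y(t,T)u$, then $\nabla u(t)$ solves \eqref{zeq} with the source term $e^{i\Delta/2t}(\nabla Q)e^{-i\Delta/2t}u(t)$. Its norm is at most $tf(t)\norm u$, and Duhamel's formula gives \eqref{grow}. For $Y_0$ we differentiate the definition.

(2) Since $f$ is integrable, \eqref{grow} implies $\norm{\nabla z(t)}=o(t)$. By \eqref{veq},
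\[
\Bigl|\frac d{dt}\int a|v|^2dy\Bigr|
=t^{-2}\Bigl|\int\nabla a\cdot\Im(\bar v\nabla v)\,dy\Bigr|
\leq t^{-2}\norm{\nabla a}_\infty\norm{\nabla z(t)} .
\]
By \eqref{grow} and Fubini's theorem,
\begin{equation}\label{fub}
\int_t^\infty s^{-2}\norm{\nabla z(s)}\,ds\leq t^{-1}\norm{\nabla z(t)}+\norm z\int_t^\infty f(s)\,ds .
\end{equation}
Hence $\int a|v|^2dy$ converges. Taking for $a$ a cutoff function with small gradient, we see that the measures $|v(t)|^2dy$ are tight. This proves the statements for $|v(t)|^2$. Those for $|z(t)|^2$ follow from Lemma~\ref{form}.
\end{proof}

The following theorem is the only place where square integrability is used.

\begin{thm}\label{TD}
Suppose $\int_1^\infty t^2f(t)^2dt<\infty$. Then
\[
Y_+=\slim_{t\to\infty}Y(1,t)Y_0(t,1)
\]
exists and is unitary.
\end{thm}

\begin{proof}
Let $z\in H^1$, $\norm z=1$, and set $m(t)=\norm{\nabla z}+\int_1^tsf(s)\,ds$. By Hardy's inequality, $m(t)/t\in L^2(1,\infty)$. Hence $fm=(tf)(m/t)$ is integrable. For $t\geq T$ we set
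\[
z_1(t)=Y_0(t,1)z,\qquad z_2(t)=Y(t,T)z_1(T).
\]
These are unit vectors, they coincide at $t=T$, and $\norm{\nabla z_k(t)}\leq m(t)$ by \eqref{grow}. Lemma~\ref{form} gives
\[
\Bigl|\frac d{dt}(z_1,z_2)\Bigr|=\bigl|(z_1,(K(t)-Q(t))z_2)\bigr|\leq f(t)m(t).
\]
Therefore
\begin{align*}
\norm{Y(1,t)Y_0(t,1)z-Y(1,T)Y_0(T,1)z}^2
&=\norm{z_1(t)-z_2(t)}^2\\
&=2-2\Re(z_1(t),z_2(t))\leq2\int_T^\infty fm\,ds .
\end{align*}
The right side tends to zero as $T\to\infty$, so $Y_+$ exists. The same argument with $Y$ and $Y_0$ interchanged shows that the adjoints converge strongly. Thus $Y_+$ is unitary.
\end{proof}

\section{Existence and completeness of the Dollard wave operators}

In this section we suppose Assumption~A. We first replace $V$, for velocities near a given point, by a potential of the kind considered in Section~2.

Let $\xi_0\neq0$ and $B=\{y\mid|y-\xi_0|<|\xi_0|/4\}$. We choose a smooth function $\chi_0$, supported in $\{|y-\xi_0|<|\xi_0|/2\}$, with $0\leq\chi_0\leq1$ and $\chi_0=1$ on $B$. We set
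\begin{equation}\label{eff}
\gamma(y)=\xi_0+\chi_0(y)(y-\xi_0),\qquad Q(t,y)=V_L(t\gamma(y)).
\end{equation}
Then $\gamma(y)=y$ on $B$, and $|\gamma(y)-\xi_0|\leq|\xi_0|/2$ everywhere. Hence Section~2 applies with $f(t)=CF(t|\xi_0|/2)$. We write
\[
U(t)=e^{-itH_0}\cF^{-1}Y(t,1),
\]
so that $U(t)z$ solves \eqref{td}.

\begin{lem}\label{red}
Let $g\in C_0^\infty(B)$ be real-valued. Then
\[
\Omega=\slim_{t\to\infty}e^{itH}g(p)U(t)
\]
exists. As $\xi_0$ runs over $\mathbb Q^n\setminus\{0\}$ and $g$ varies, the closed linear span of the ranges of the operators $\Omega$ contains $\cH_c(H)$.
\end{lem}

\begin{proof}
Take a real-valued $\chi\in C_0^\infty(B)$ with $\chi=1$ on $\supp g$, and set $M(t)=\chi(x/t)g(p)$. Let $z\in H^1$, $z(t)=Y(t,1)z$ and $\varphi(t)=U(t)z$. Since $V_L(x)=Q(t,x/t)$ on the support of $\chi(x/t)$, we have
\[
\frac d{dt}e^{itH}M(t)\varphi(t)=e^{itH}N(t)\varphi(t),
\]
where
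\begin{align*}
N(t)={}&-t^{-2}\Bigl((\nabla\chi)(x/t)\cdot(x-tp)+\tfrac i2(\Delta\chi)(x/t)\Bigr)g(p)\\
&+i\chi(x/t)\,[Q(t,x/t),g(p)]+iV_SM(t).
\end{align*}
The differentiation is justified because $M(t)$ maps $H^{-2}$ to $H^2$. By \eqref{dict}, the first term applied to $\varphi(t)$ has norm at most $Ct^{-2}\norm{z(t)}_{H^1}$. The kernel of the commutator is bounded by $Cf(t)|x-x'||(\cF^{-1}g)(x-x')|$, so its norm is at most $Cf(t)$. The norm of the last term is at most $CF_S(t|\xi_0|/2)$. By \eqref{fub}, $e^{itH}M(t)\varphi(t)$ has a limit, which we call $\Omega z$, and
\begin{equation}\label{cook}
\norm{\Omega z-e^{iTH}M(T)\varphi(T)}\leq C\norm{(x/T-p)\varphi(T)}+\delta(T)\norm z .
\end{equation}
Here $C$ and $\delta(T)$ do not depend on $z$, and $\delta(T)\to0$ as $T\to\infty$.

Since $(1-\chi)g=0$, Lemma~\ref{form} with $a=(1-\chi)^2$ gives
\[
\norm{(1-\chi(x/t))g(p)\varphi(t)}^2\leq Ct^{-1}\norm z\norm{z(t)}_{H^1}\to0 .
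\]
This proves the existence of the limit in the statement on $H^1$, and hence on $L^2$.

Now let $\psi\in\cH_c(H)$, and define $z_T\in H^1$ by $U(T)z_T=M(T)e^{-iTH}\psi$. We have
\[
(x/T-p)M(T)=(x/T)\chi(x/T)\,g(p)-\chi(x/T)\,pg(p)+O(1/T).
\]
By \eqref{av}, it follows that $\norm{(x/T-p)U(T)z_T}\to0$. Also by \eqref{av}, $e^{iTH}M(T)^2e^{-iTH}\psi$ converges to $g(P^+)^2\psi$. Thus \eqref{cook} shows that $\Omega z_T\to g(P^+)^2\psi$.

Finally, choose a locally finite partition of unity $\sum_kg_k^2=1$ on $\R^n\setminus\{0\}$ subordinate to the balls $B$ with rational centers. The spectral measure of $P^+$ vanishes on $\{0\}$, so $\psi=\sum_kg_k(P^+)^2\psi$. This proves the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
By \eqref{L2}, Theorem~\ref{TD} applies to the potential \eqref{eff}. For $z\in L^2$ we set $\tilde z(y)=\exp(-i\int_0^1V_L(sy)\,ds)\,z(y)$. Since $Q(t,y)=V_L(ty)$ on $\supp g$,
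\[
e^{itH}e^{-iS_D(t,p)}\cF^{-1}(gz)
=e^{itH}g(p)U(t)\,Y(1,t)Y_0(t,1)\tilde z\longrightarrow\Omega Y_+\tilde z .
\]
The vectors $\cF^{-1}(gz)$ span a dense subspace, so $W_+$ exists and is an isometry. Since $Y_+$ is unitary, $\Ran W_+$ contains the range of each $\Omega$. By Lemma~\ref{red}, it contains $\cH_c(H)$.

For $\xi\neq0$ we have $S_D(t+s,\xi)-S_D(t,\xi)\to s\xi^2/2$ as $t\to\infty$. This implies $e^{-isH}W_+=W_+e^{-isH_0}$, and hence $\Ran W_+\subset\cH_{ac}(H)\subset\cH_c(H)$.
\end{proof}

\section{Singular asymptotic velocity}

The potentials constructed in this section and the next are smooth, satisfy Assumption~A with $V_S=0$, and have the properties
\begin{equation}\label{mourre}
V\geq0,\qquad (x\cdot\nabla)^mV(x)\to0\quad\text{as }|x|\to\infty,\quad m=0,1,2 .
\end{equation}
By the Mourre theory and the Froese--Herbst theorem, the second property implies that $H$ has no singular continuous spectrum and no positive eigenvalues \cite[Chapter~4]{CFKS}. The first property excludes the other eigenvalues. Thus $\cH=\cH_{ac}(H)$, which is assertion (2) of Theorems~\ref{T2} and \ref{T3}.

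\begin{lem}\label{crit}
Suppose Assumption~A and $\cH=\cH_c(H)$.\newline
(1) For a unit vector $z\in H^1$, the spectral measure of $P^+$ in the state $\Omega z$ is $g^2\mu_z$.\newline
(2) If the spectral measure of $P^+$ is singular, then $e^{itH}e^{-iS(t,p)}\to0$ weakly as $t\to\infty$, for every real-valued measurable $S$.
\end{lem}

\begin{proof}
(1) follows from \eqref{av}, Lemma~\ref{meas}(2), and $\norm{e^{-itH}\Omega z-g(p)U(t)z}\to0$.

(2) Let $\psi$, $\varphi$ be unit vectors and $\varepsilon>0$. The spectral measure of $P^+$ in the state $\psi$ and the measure $|\cF\varphi|^2d\xi$ are mutually singular. Hence there is a real continuous function $a$ of compact support with $\norm{(1-a(P^+))\psi}<\varepsilon$ and $\norm{a(p)\varphi}<\varepsilon$. We have
\[
|(e^{-itH}\psi,e^{-iS(t,p)}\varphi)|\leq\norm{(1-a(p))e^{-itH}\psi}+\norm{a(p)\varphi},
\]
and by \eqref{av} the right side is less than $2\varepsilon$ for large $t$.
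\end{proof}

Corollary~\ref{C} follows from part (2), Theorems~\ref{T1}--\ref{T3}, and the known sufficiency of \eqref{L1}. With $a(x/t)$ in place of $a(p)$, the same proof excludes comparison dynamics of the form $t^{-n/2}e^{iS(t,x)}\varphi(x/t)$.

From now on $n\geq2$. We fix $w\in C_0^\infty((1,2))$ with $w\geq0$ and $\int w(r)\,dr/r=1$. For $\gamma$ as in \eqref{eff} we write $\ell(y)=|\gamma(y)|$. Since $|\xi_0|/2\leq\ell\leq3|\xi_0|/2$, the function $w(t\ell(y)/R)$ vanishes unless $t$ belongs to
\[
I(R)=[c_1R,6c_1R],\qquad c_1=\frac2{3|\xi_0|}.
\]

We now define the potential of Theorem~\ref{T2}. Let $c_0>0$ be a small constant, and set $\eta(R)=\min(1,c_0R^{3/2}F(2R))$. Since $F$ is nonincreasing and \eqref{L2} fails, the sum of $\eta(R)^2$ over dyadic $R$ diverges. We choose dyadic numbers $R_1<R_2<\cdots$ and numbers $0<\omega_j\leq\eta(R_j)$ such that, with $\lambda_j=R_j^{1/2}$,
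\begin{equation}\label{seq}
\omega_j\to0,\qquad\sum_j\omega_j^2=\infty,\qquad
q_j:=\frac{\lambda_{j-1}}{\lambda_j}\leq\frac14,\qquad q_j\to0 .
\end{equation}
This can be done in stages $k=4,5,\dots$. At stage $k$, the sum of $\eta(R)^2$ diverges along one of the progressions $R=2^{km+b}$, $0\leq b<k$. We take finitely many terms of this progression, each at least $2^k$ times all those chosen at earlier stages, such that $\sum(\eta(R)/k)^2\geq1$. We give them the weights $\omega=\eta(R)/k$.

We set
\begin{equation}\label{V1}
V(x)=\sum_j\frac{\omega_j}{R_j}\,w\Bigl(\frac{|x|}{R_j}\Bigr)
\Bigl(1+\cos\frac{\lambda_jx_1}{|x|}\Bigr).
\end{equation}
On the shell $R_j<|x|<2R_j$ we have $|\partial^\alpha V|\leq C_\alpha\omega_jR_j^{-1-|\alpha|/2}$, where $C_\alpha$ depends only on $\alpha$, $w$ and $n$. Hence assertion (1) of Theorem~\ref{T2} holds if $c_0$ is small. Assumption~A and \eqref{mourre} also hold.

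Fix $\xi_0$ and a unit vector $z\in H^1$, and write $\mu=\mu_z$. Constants may depend on these data. The function $\theta=\gamma_1/|\gamma|$ is smooth with bounded derivatives, and $\nabla\theta\neq0$ on
\[
B'=B\setminus\R e_1 ,
\]
where $e_1$ is the first coordinate vector. The potential \eqref{eff} is
\[
Q(t,y)=\sum_j\omega_jR_j^{-1}w(t\ell(y)/R_j)\bigl(1+\cos\lambda_j\theta(y)\bigr).
\]
The intervals $I_j=I(R_j)$ are disjoint. We may take $f$ supported in their union, with
\begin{equation}\label{fj}
\int_{I_j}tf\,dt\leq C\omega_j\lambda_j,\qquad\int_{I_j}f\,dt\leq C\omega_j/\lambda_j .
\end{equation}
For large $j$, the solution $z(t)$ is constant between $I_j$ and $I_{j+1}$, and we denote its value there by $z_j$.

The influence of the other shells on the $j$-th one is measured by
\[
A_j=\lambda_j^{-1}\Bigl(1+\sum_{m<j}\omega_m\lambda_m\Bigr),\qquad
D_j=\lambda_j\sum_{m>j}\omega_m/\lambda_m .
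\]
These numbers are at most $1$, and they satisfy
\begin{equation}\label{rec}
A_j=q_j(A_{j-1}+\omega_{j-1}),\qquad D_j=q_{j+1}(D_{j+1}+\omega_{j+1}).
\end{equation}
By \eqref{grow} and \eqref{fj},
\begin{equation}\label{zj}
\norm{z_{j-1}}_{H^1}\leq C\lambda_jA_j .
\end{equation}

\begin{lem}\label{wkb}
For $\kappa\in\{0,1,-1\}$, $\lambda\geq1$, $u\in H^1$, and $\sigma$ in a bounded set,
\[
\bigl\|e^{i\sigma\Delta/2\lambda^2}(e^{i\kappa\lambda\theta}u)
-e^{-i\sigma\kappa^2|\nabla\theta|^2/2}e^{i\kappa\lambda\theta}u\bigr\|
\leq C\lambda^{-1}\norm u_{H^1}.
\]
\end{lem}

\begin{proof}
The left side equals $\norm{(e^{-i\sigma L}-e^{-i\sigma L_0})u}$, where
\[
L=\tfrac12(-i\lambda^{-1}\nabla+\kappa\nabla\theta)^2,\qquad L_0=\tfrac12\kappa^2|\nabla\theta|^2 .
\]
Since $e^{-i\sigma L_0}$ is bounded on $H^1$ and $H^2$, Duhamel's formula bounds this by $C(\lambda^{-1}\norm u_{H^1}+\lambda^{-2}\norm u_{H^2})$ when $u\in H^2$. We apply this bound to the part of $u$ with frequencies at most $\lambda$. The remaining part has norm at most $\lambda^{-1}\norm{\nabla u}$.
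\end{proof}

The next lemma says that the $j$-th shell leaves a modulation of size $\omega_j$ in the distribution of the velocity. Its profile is
\[
c(y)=-\int_0^\infty w(s\ell(y))\sin\frac{|\nabla\theta(y)|^2}{2s}\,ds .
\]

\begin{lem}\label{shell}
Let $a$ be a smooth function supported in a fixed compact subset of $B'$, with $\norm a_\infty\leq1$ and $\norm{\nabla a}_\infty\leq\lambda_jA_j$. Then, for large $j$,
\[
\Bigl|\int a\,(\cos\lambda_j\theta-\omega_jc)\,d\mu\Bigr|\leq C\varepsilon_j,
\qquad\varepsilon_j=\omega_j^2+A_j+A_{j+1}+D_j ,
\]
with $C$ independent of $j$ and $a$.
\end{lem}

\begin{proof}
Since $\int_{I_j}\norm{K(t)}\,dt\leq C\omega_j$, the Dyson series gives
\[
z_j=z_{j-1}-i\int_{I_j}e^{i\Delta/2t}Q(t)e^{-i\Delta/2t}z_{j-1}\,dt+O(\omega_j^2)
\]
in $L^2$. We substitute $t=\lambda_j^2s$ and use Lemma~\ref{wkb}, first with $\kappa=0$ and $u=z_{j-1}$, and then with $\kappa=0,\pm1$ and $u=w(s\ell)z_{j-1}$. In view of \eqref{zj}, we obtain
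\[
z_j=(1-i\omega_j\beta_0-i\omega_j\beta\cos\lambda_j\theta)z_{j-1}+O(\omega_j^2+\omega_jA_j),
\]
where
\[
\beta_0=\int_0^\infty w(s\ell)\,ds,\qquad
\beta=\int_0^\infty w(s\ell)e^{-i|\nabla\theta|^2/2s}\,ds .
\]
Since $\beta_0$ is real and $\Im\beta=c$, this implies
\begin{equation}\label{riesz}
|z_j|^2=(1+2\omega_jc\cos\lambda_j\theta)|z_{j-1}|^2+O(\varepsilon_j)\quad\text{in }L^1 .
\end{equation}

The gradient of $a(\cos\lambda_j\theta-\omega_jc)$ is $O(\lambda_j)$. We use \eqref{rate} at the left endpoint of $I_{j+1}$, together with \eqref{fj} and \eqref{zj}. This allows us to replace $d\mu$ by $|z_j|^2dy$, with an error of at most
\[
C\lambda_j\Bigl(A_{j+1}/\lambda_{j+1}+\sum_{m>j}\omega_m/\lambda_m\Bigr)\leq C(A_{j+1}+D_j).
\]
By \eqref{riesz}, the integral in the statement is therefore
\[
\int a\,(\cos\lambda_j\theta+\omega_jc\cos2\lambda_j\theta)\,|z_{j-1}|^2dy+O(\varepsilon_j).
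\]
On the support of $a$, $|\nabla\theta|$ is bounded from below. One integration by parts bounds the last integral by $C\lambda_j^{-1}\norm{a|z_{j-1}|^2}_{W^{1,1}}\leq CA_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
It remains to prove assertion (3). The vectors with singular spectral measure form a closed subspace. By Lemmas~\ref{red} and \ref{crit}(1), it therefore suffices to show that $\mu$ has no absolutely continuous part in $B'$.

For large $k$, let $l=l(k)$ be the least integer with $\sum_{j=k}^l\omega_j^2\geq1$. For $k-1\leq j\leq l$ we set
\[
s_j=\sum_{m=k}^j\omega_m^2,\qquad
\Pi_{k,j}(u)=\prod_{m=k}^j(1+i\omega_m\cos\lambda_mu),\quad u\in\R .
\]
Then $s_l\leq2$, $s_l\to1$ as $k\to\infty$, and $|\Pi_{k,j}|\leq e^{s_j/2}\leq e$. We compute the limit of $\Pi_{k,l}(\theta)$ in two ways.

We first note that
\begin{equation}\label{small}
\sum_{j=k}^l\omega_j\varepsilon_j\to0\quad\text{as }k\to\infty .
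\end{equation}
Indeed, let $\norm\cdot_*$ be the $\ell^2$-norm over $k\leq j\leq l+1$, and let $\bar q=\sup_{j\geq k}q_j$. Then $\norm\omega_*\leq2$, and \eqref{rec} gives $\norm A_*\leq\bar q(\norm A_*+4)$, and likewise for $D$. Hence the sum in \eqref{small} is at most $2\sup_{j\geq k}\omega_j+C\bar q$, which tends to zero by \eqref{seq}.

Let $a\in C_0^\infty(B')$, and set $a_j=a\,\Pi_{k,j}(\theta)\,e^{i(s_l-s_j)c}$. These functions are uniformly bounded, $\norm{\nabla a_{j-1}}_\infty\leq C\lambda_jA_j$, and
\[
a_j-a_{j-1}=i\omega_ja_{j-1}(\cos\lambda_j\theta-\omega_jc)+O(\omega_j^3).
\]
By Lemma~\ref{shell} and \eqref{small}, $\int(a_l-a_{k-1})\,d\mu\to0$. In other words,
\begin{equation}\label{lim1}
\int a\,(\Pi_{k,l}(\theta)-1)\,d\mu\longrightarrow\int a\,(e^{ic}-1)\,d\mu .
\end{equation}
Since the products are uniformly bounded, \eqref{lim1} extends to all $a\in L^1(B',\mu)$.

On the other hand, $\Pi_{k,l}-1$ is a trigonometric polynomial whose frequencies have absolute value at least $2\lambda_k/3$. The functions with compactly supported Fourier transform are dense in $L^1(\R)$. Hence $\Pi_{k,l}-1\to0$ in the weak-$*$ topology of $L^\infty(\R)$.

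Let $E\subset B'$ be a Borel set such that $1_E\mu$ is the absolutely continuous part of $\mu$ in $B'$, and take $a=1_E(e^{-ic}-1)$. The image of $a\mu$ under $\theta$ is absolutely continuous, because $\nabla\theta\neq0$ on $B'$. Thus the left side of \eqref{lim1} tends to zero, and
\[
\int_E|e^{ic}-1|^2\,d\mu=0 .
\]
For $y\in B$ we have
\[
c(y)=-\frac1{|y|}\int_1^2w(r)\sin\Bigl(\frac{1-y_1^2/|y|^2}{2r|y|}\Bigr)dr .
\]
The right side is real analytic on the connected set $\R^n\setminus\{0\}$. It vanishes on the axis $\R e_1$ and is negative off the axis when $|y|\geq1$, so it is not constant. Hence $e^{ic}\neq1$ almost everywhere in $B$, and we conclude that $\mu(E)=0$.
\end{proof}

\section{Scattering into countably many directions}

A bound on the second derivatives allows many consecutive shells to have the same angular profile. Their effects then add linearly, and together they move the velocity along a gradient flow.

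Let $\varepsilon>0$. We call $w_*$ an \emph{$\varepsilon$-profile} if it is a finite sum
\[
w_*(r)=\sum_R\omega_R\,w(r/R),\qquad0\leq\omega_R\leq\varepsilon,\quad\sum_R\omega_R=1,
\]
over dyadic $R\geq1/\varepsilon$. For probability measures we use the distance
\[
d(\mu,\mu')=\sup\Bigl\{\Bigl|\int a\,d(\mu-\mu')\Bigr|\Bigm|\norm a_\infty+\norm{\nabla a}_\infty\leq1\Bigr\},
\]
which metrizes weak convergence.

\begin{lem}\label{flow}
Fix $\xi_0\neq0$, a unit vector $z\in\cS$, and real-valued functions $V^0\in C_0^\infty(\R^n)$ and $h\in C^\infty(S^{n-1})$. Let $\Gamma^\tau$ be the flow of $-\nabla\tilde h$, where $\tilde h=h(\gamma/|\gamma|)$. Let $\mu^0$ and $\mu^1$ be the measures $\mu_z$ for the potentials $V^0$ and $V^0+w_*(|x|)h(\hat x)$, respectively. Then
\[
d(\mu^1,\Gamma^1_*\mu^0)\to0\quad\text{as }\varepsilon\to0,
\]
uniformly over all $\varepsilon$-profiles $w_*$.
\end{lem}

\begin{proof}
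It suffices to show that, for each $a_0\in C_0^\infty(\R^n)$,
\begin{equation}\label{goal}
\int a_0\,d\mu^1=\int a_0\circ\Gamma^1\,d\mu^0+O(\varepsilon).
\end{equation}
Let $v(t)$ be the solution of \eqref{veq} for the second potential. It belongs to all Sobolev spaces, since $Q$ is smooth with bounded derivatives. Let $T=c_1/\varepsilon$ with $\varepsilon$ small. Up to time $T$ only $V^0$ acts, and it does so only during a fixed bounded interval. Thus $\norm{\nabla v(T)}\leq C$, and for $t\geq T$ we have
\[
Q=b\tilde h,\qquad b(t,y)=w_*(t\ell(y)).
\]

Set $\omega(t)=\sum_R\omega_R1_{I(R)}(t)$ and $\nu(t)=\norm{\nabla v(t)}/t$. All the derivatives $\partial_y^\alpha(t\partial_t)^mb$ are $O(\omega(t))$. By \eqref{grow}, $\nu(t)\leq Ct^{-1}(1+\int_T^t\omega\,ds)$. Consequently
\begin{equation}\label{nu}
\sup_{t\geq T}(\omega+\nu)\leq C\varepsilon,\qquad\int_T^\infty(\omega+\nu)\,\frac{dt}t\leq C .
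\end{equation}

We write $\rho=|v|^2$ and $J=\Im(\bar v\nabla v)$. The equation \eqref{veq} implies
\[
\partial_t\rho=-t^{-2}\operatorname{div}J,\qquad
\partial_tJ=-t^{-2}\operatorname{div}\Re(\nabla\bar v\otimes\nabla v)+\tfrac14t^{-2}\nabla\Delta\rho-\rho\nabla Q .
\]
For a smooth function $a(t,y)$, compactly supported in $y$, let
\[
X(t)=\int a\rho\,dy+t^{-1}\int\nabla a\cdot J\,dy .
\]
In the derivative of $X$ the two terms $\pm t^{-2}\int\nabla a\cdot J\,dy$ cancel, and we find
\begin{align}\label{X}
X'(t)={}&\int(\partial_ta-t^{-1}\nabla Q\cdot\nabla a)\rho\,dy+t^{-1}\int\nabla\partial_ta\cdot J\,dy\\
&+t^{-3}\int\bigl(\nabla\bar v\cdot(\nabla^2a)\nabla v-\tfrac14\rho\,\Delta^2a\bigr)dy .\notag
\end{align}

We choose $a$ so that the first integrand is small. Let $\Phi(\tau,y)=a_0(\Gamma^\tau(y))$, which solves $\partial_\tau\Phi=-\nabla\tilde h\cdot\nabla_y\Phi$. We set
\[
\tau(t,y)=\int_t^\infty b(s,y)\,\frac{ds}s,\qquad
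a=\Phi(\tau,y)+b\tilde h\,\nabla\log\ell\cdot(\nabla_y\Phi)(\tau,y).
\]
Then $0\leq\tau\leq1$, $a(T)=a_0\circ\Gamma^1$, and $a(t)=a_0$ for large $t$. Moreover,
\[
\partial_t\tau=-b/t,\qquad\nabla\tau=-b\,\nabla\log\ell,\qquad
\nabla Q=b\nabla\tilde h+t(\partial_tb)\tilde h\,\nabla\log\ell .
\]
It follows that the $y$-derivatives of $a$ are uniformly bounded, that $\nabla\partial_ta=O(\omega/t)$, and that
\[
\nabla a=\nabla_y\Phi+O(\omega),\qquad
\partial_ta=t^{-1}\nabla Q\cdot\nabla_y\Phi+O(\omega^2/t).
\]
Since $\nabla Q=O(\omega)$, \eqref{X} now gives
\[
|X'(t)|\leq Ct^{-1}(\omega^2+\omega\nu+\nu^2+t^{-2}).
\]
By \eqref{nu}, $\int_T^\infty|X'|\,dt\leq C\varepsilon$. We have $X(t)\to\int a_0\,d\mu^1$ as $t\to\infty$. Finally, \eqref{nu} and the estimate \eqref{rate} for $V^0$ give $X(T)=\int a_0\circ\Gamma^1\,d\mu^0+O(\varepsilon)$. This proves \eqref{goal}.
\end{proof}

As long as a trajectory of $\Gamma^\tau$ stays in $B$, the speed $|y|$ is constant along it, and the direction $\hat y$ follows the vector field $-|y|^{-2}\nabla h$ on the sphere.

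\begin{proof}[Proof of Theorem~\ref{T3}]
Choose a countable subset of $\cS$ which is dense in the unit sphere of $L^2$. We enumerate all pairs $(\xi_0,z)$ with $\xi_0\in\mathbb Q^n\setminus\{0\}$ and $z$ in this subset.

We construct inductively smooth potentials $V^{(k)}$ supported in balls $\{|x|\leq L_k\}$, increasing finite sets $Z_k\subset S^{n-1}$, and numbers $0<r_{k+1}\leq8^{-k-1}$. The closed spherical caps of radius $2r_{k+1}$ centered at the points of $Z_k$ will be disjoint. We start with $V^{(0)}=0$, $L_0=1$, $Z_0=\emptyset$ and $r_1=1/8$. Let $\mu_m^{(k)}$ be the measure $\mu_z$ for the $m$-th pair and the potential $V^{(k)}$. It is absolutely continuous, because $z(t)$ is constant for large $t$.

Suppose step $k-1$ is complete. We take the closed caps of radius $2r_k$ centered at $Z_{k-1}$. By Vitali's covering theorem, we can add finitely many closed caps of radius at most $2r_k$, keeping all the caps disjoint, so that the uncovered part of the sphere has arbitrarily small measure. Thus we can arrange that the union of the open caps contains a compact set $\Lambda_k$ with
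\begin{equation}\label{cover}
\mu_m^{(k-1)}(\{y\mid\hat y\notin\Lambda_k\})\leq2^{-k}\quad\text{for }m\leq k .
\end{equation}
We may suppose that $\Lambda_k$ contains the closed $r_k$-neighborhood of $Z_{k-1}$. Let $Z_k$ be the set of all the centers, and choose $r_{k+1}$ as required above.

Next we choose $h_k\in C^\infty(S^{n-1})$ as follows. Outside the caps it equals $4k^2r_k^2$. On each cap it is a nondecreasing function of the distance to the center, with slope at most $2k^2r_k$. The slope equals $2k^2r_k$ at all distances which are at least $2^{-k}r_{k+1}$ and at most the largest distance attained on $\Lambda_k$ in that cap. Then
\[
0\leq h_k\leq2^{-k},\qquad|\nabla h_k|\leq2^{-k},
\]
and the flow of $-\nabla h_k$ has the following property.
\begin{itemize}
\item[($*$)] After any time $\sigma\geq k^{-2}$, each point of $\Lambda_k$ lies within distance $2^{-k}r_{k+1}$ of the center of its cap.
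\end{itemize}

Since \eqref{L1} fails, the sum of $R^2G(2R)$ over dyadic $R$ diverges. Hence for any $\varepsilon,\delta>0$ there is an $\varepsilon$-profile $w_k$ with $\omega_R\leq\delta R^2G(2R)$. We take $\delta$ so small, depending on $h_k$, that
\[
|\nabla^2(w_k(|x|)h_k(\hat x))|\leq G(|x|),
\]
and we set $V^{(k)}=V^{(k-1)}+w_k(|x|)h_k(\hat x)$. By Lemma~\ref{flow}, we can take $\varepsilon\leq1/(3L_{k-1})$ so small that
\begin{equation}\label{close}
d\bigl(\mu_m^{(k)},(\Gamma_{m,k})_*\mu_m^{(k-1)}\bigr)\leq2^{-k}r_{k+1}\quad\text{for }m\leq k .
\end{equation}
Here $\Gamma_{m,k}$ is the map $\Gamma^1$ associated with $h_k$ and the $m$-th pair. This completes step $k$.

Let $V=\lim_kV^{(k)}$. The shells are disjoint, so $V$ is smooth and satisfies assertion (1) and \eqref{mourre}. Its gradient is bounded by the nonincreasing integrable function
\[
C\sum_k2^{-k}\sum_R\omega_RR^{-1}1_{[0,2R]}
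\]
of $|x|$, where the inner sum runs over the shells of step $k$. Thus Assumption~A holds.

To prove assertion (3), let $Z=\bigcup_kZ_k$. We fix $m$ and omit it from the notation. Let $\mu$ be the measure $\mu_z$ for $V$. At the time $t_k=2L_k/|\xi_0|$, the potential $V^{(k)}$ has ceased to act in \eqref{eff}, and $V-V^{(k)}$ has not yet begun to act. Hence $\mu^{(k)}=|z(t_k)|^2dy$ for large $k$, and $\mu^{(k)}\to\mu$ weakly.

Let $a\in C_0^\infty(B)$, $0\leq a\leq1$. For $j\leq k$ we set
\[
\zeta_{j,r}(y)=\bigl(1-\dist(\hat y,Z_j)/r\bigr)_+,\qquad
p_{j,k}=\int a\,\zeta_{j,r_{k+1}}\,d\mu^{(k)} .
\]
The gradient of $a\zeta_{j,r_{k+1}}$ is $O(1/r_{k+1})$, and $|\Gamma_k(y)-y|\leq C2^{-k}$. Thus \eqref{close} gives, for large $k$,
\[
p_{j,k}\geq\int a\,(\zeta_{j,r_{k+1}}\circ\Gamma_k)\,d\mu^{(k-1)}-C2^{-k} .
\]
For large $k$, the trajectories starting in $\supp a$ stay in $B$ up to time $1$, and $|y|\leq k$ on $B$. By ($*$), the inequality $\zeta_{j,r_{k+1}}(\Gamma_k(y))\geq1-2^{-k}$ then holds for $y\in\supp a$ in two cases: when $j=k$ and $\hat y\in\Lambda_k$, and when $j<k$ and $\zeta_{j,r_k}(y)\neq0$. Using \eqref{cover} in the first case, we obtain
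\[
p_{k,k}\geq\int a\,d\mu^{(k-1)}-C2^{-k},\qquad
p_{j,k}\geq p_{j,k-1}-C2^{-k}\quad(j<k).
\]
Therefore $p_{j,k}\geq\int a\,d\mu^{(j-1)}-C2^{-j}$ for large $j$ and all $k\geq j$.

For fixed $r>0$ we have $\zeta_{j,r}\geq\zeta_{j,r_{k+1}}$ when $k$ is large. Letting first $k\to\infty$ and then $r\to0$, we find
\[
\int_{\{\hat y\in Z_j\}}a\,d\mu\geq\int a\,d\mu^{(j-1)}-C2^{-j} .
\]
Now let $j\to\infty$. It follows that the restriction of $\mu$ to $B$ is concentrated on $\{y\mid\hat y\in Z\}$. By Lemma~\ref{crit}(1), $\Omega z$ belongs to the spectral subspace of $P^+$ for this set. By Lemma~\ref{red}, these vectors span a dense subspace of $\cH$, and assertion (3) follows.
\end{proof}

\appendix
\section{Comparison with the earlier conditions}

For a nonincreasing function $F$, condition \eqref{old} says that the numbers $R^{3/2}F(R)$, $R$ dyadic, are summable. Condition \eqref{L2} says that they are square summable. Hence \eqref{old} implies \eqref{L2}.

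We show that Theorem~\ref{T1} covers potentials which are not sums $V_0+V_1+V_2$ with
\[
|V_0|\leq F_S(|x|),\qquad|\nabla V_1|\leq F(|x|),\qquad|\nabla^2V_2|\leq G(|x|),
\]
where the majorants are nonincreasing, $F_S$ is integrable, and \eqref{old} and \eqref{L1} hold.

Let $V$ be given by \eqref{V1} with $R_j=16^j$ and $\omega_j=1/j$. Then $\nabla V=O(|x|^{-3/2}/\log|x|)$, so Theorem~\ref{T1} applies. Choose $r_0$ with $w(r_0)>0$, and consider the second difference
\[
\delta_j=V(x+\lambda_je_1)-2V(x)+V(x-\lambda_je_1),\qquad x=r_0R_je_2 .
\]
From \eqref{V1} we find
\[
R_j\delta_j/\omega_j\longrightarrow2w(r_0)\bigl(\cos(1/r_0)-1\bigr)\neq0 ,
\]
and hence $\sum_jR_j|\delta_j|=\infty$. A decomposition as above would give
\[
R_j|\delta_j|\leq4R_jF_S(R_j)+2R_j^{3/2}F(R_j)+R_j^2G(R_j),
\]
and the right side is summable. Thus no such decomposition exists.

\end{document}
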